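\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sm}[1]{\langle #1\rangle}

\title{On the positive product formulas and Gibbs measures\\ associated with the Whittaker functions of $GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find all functions $F$ such that, for every $n$, the product $F(\lambda_1)\cdots F(\lambda_n)$ is an average of normalized $GL_n(\R)$ Whittaker functions against a probability measure independent of the spectral parameters. They are products of a Gaussian and of Gamma functions. This is the Whittaker counterpart of the Edrei--Voiculescu theorem and of Kerov's conjecture on Macdonald-positive specializations. The main step shows that a Gamma factor can be cancelled from such a product formula without loss of positivity. As consequences, we classify the Gibbs measures on infinite geometric Gelfand--Tsetlin patterns and identify the limits of normalized Whittaker functions as the rank tends to infinity.
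\end{abstract}

\section{Introduction}

Suppose that for each $n$ we are given special functions $\phi_\lambda(x)$ which depend symmetrically on $\lambda=(\lambda_1,\dots,\lambda_n)$ and satisfy $\phi_0=1$. We say that a function $F$ of one variable has a \emph{positive product formula} in this family if
\begin{equation}\label{eq:product}
F(\lambda_1)\cdots F(\lambda_n)=\int\phi_\lambda(x)\,\mu_n(dx)\qquad(n=1,2,\dots),
\end{equation}
where the $\mu_n$ are probability measures which do not depend on $\lambda$.

Finding all such $F$ is the basic problem of harmonic analysis in infinite rank. For Schur functions they give the extreme characters of $U(\infty)$, and are described by the Edrei--Voiculescu theorem \cite{Edrei,Voiculescu}. For unitary orbital integrals they are the transforms of Schoenberg's totally positive functions \cite{Schoenberg,Pickrell,OV}. The problem has also been solved for Jack polynomials \cite{OO} and for multivariate Bessel functions \cite{AN}. Its version for Macdonald symmetric functions was Kerov's conjecture, proved by Matveev \cite{Matveev}; see \cite{Cuenca} for a related boundary problem and \cite{Gorin} for the recent law of large numbers.

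The \emph{Whittaker functions} of $GL_n(\R)$ are the eigenfunctions of the quantum Toda chain. For $n=2$ they reduce to the kernel $K_\nu$ of the Kontorovich--Lebedev transform. In this family, formulas of the type \eqref{eq:product} underlie the exactly solvable polymer models. A Gaussian $F$ corresponds to the O'Connell--Yor polymer \cite{OConnell}, and a product of at least $n$ Gamma functions to the log-gamma polymer \cite{COSZ,OSZ}. Such measures arise as limits of Macdonald processes \cite{BC}. The converse question, whether there are solutions of any other kind, has to our knowledge remained open. Matveev's theorem does not answer it, since a solution of \eqref{eq:product} is not known beforehand to be a limit of Macdonald-positive specializations.

We answer this question completely. The solutions are
\begin{equation}\label{eq:Fomega}
F(\lambda)=e^{c\lambda+\gamma\lambda^2/2}\prod_i\frac{\Gamma(\alpha_i+\lambda)}{\Gamma(\alpha_i)\,\alpha_i^{\lambda}}\prod_j\frac{\Gamma(\beta_j-\lambda)}{\Gamma(\beta_j)\,\beta_j^{-\lambda}},
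\end{equation}
where $c\in\R$, $\gamma\ge0$, $\alpha_i,\beta_j>0$, $\sum\alpha_i^{-1}+\sum\beta_j^{-1}<\infty$, and either $\gamma>0$ or there are infinitely many Gamma factors. No moment or regularity assumption is made.

Our main step resembles the method by which Sousa, Guerra and Yakubovich \cite{SGY} obtained a product formula for the classical Whittaker function, a formula which helped suggest our question. They first derive a formula which carries unwanted Gamma factors. They then recognize these factors as the eigenvalue of a Laplace-type integral operator and cancel that operator, which leaves a positive kernel free of the spectral parameter. We show that a cancellation of this kind is possible in every rank, even though the measures in \eqref{eq:product} are unknown: a first singularity of $F$ at $\beta>0$ forces a factor $\Gamma(\beta-\lambda)$, and the quotient again satisfies \eqref{eq:product}. Removing singularities one at a time is the strategy of Aissen, Schoenberg and Whitney \cite{ASW} and of Matveev \cite{Matveev}. The entire function that remains is identified by combining a moment formula in the style of \cite{BC} with a correlation inequality.

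The classification has two consequences. It gives all Gibbs measures on infinite triangular arrays with the exponential interaction of the Toda chain, that is, all homogeneous Whittaker processes of infinite depth. It also gives all characteristic functions which occur as limits of normalized Whittaker functions of growing rank.

Section~\ref{sec:prelim} recalls the known facts that we use. The classification is proved in Section~\ref{sec:main}. Gibbs measures are treated in Section~\ref{sec:gibbs}, and the limits of Whittaker functions in Section~\ref{sec:limits}.

\section{Preliminaries}\label{sec:prelim}

We write $\sm{x}$ for the sum of the coordinates of a vector $x$. For $x\in\R^{n+1}$ and $y\in\R^n$ put
\[
Q_\theta(x,y)=\exp\Bigl(\theta\bigl(\sm{x}-\sm{y}\bigr)-\sum_{i=1}^n\bigl(e^{y_i-x_i}+e^{x_{i+1}-y_i}\bigr)\Bigr).
\]
The Whittaker functions $\Psi_\lambda(x)$, for $\lambda\in\mathbb{C}^n$ and $x\in\R^n$, are given by Givental's recursion
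\[
\Psi_{\lambda_1}(x)=e^{\lambda_1x},\qquad \Psi_{(\lambda,\theta)}(x)=\int_{\R^n}Q_\theta(x,y)\Psi_\lambda(y)\,dy .
\]
They are smooth in $x$, entire and symmetric in $\lambda$, and satisfy \cite{GKLO,OConnell}
\begin{equation}\label{eq:toda}
H\Psi_\lambda=-(\lambda_1^2+\dots+\lambda_n^2)\Psi_\lambda,\qquad H=-\Delta+2\sum_{i=1}^{n-1}e^{x_{i+1}-x_i}.
\end{equation}
The recursion shows at once that
\begin{equation}\label{eq:symm}
\Psi_\lambda(-x_n,\dots,-x_1)=\Psi_{-\lambda}(x),\qquad
\Psi_\lambda(x_1+c,\dots,x_n+c)=e^{c\sm{\lambda}}\Psi_\lambda(x).
\end{equation}
The normalized functions are $\phi_\lambda=\Psi_\lambda/\Psi_0$. If $\lambda$ has fewer coordinates than $x$, it is completed by zeros.

For $x\in\R^n$, let $\PP_x$ be the law of the triangular array $(X^1,\dots,X^n)$, $X^k\in\R^k$, in which $X^n=x$ and the other rows have joint density $\Psi_0(x)^{-1}\prod_{k<n}Q_0(X^{k+1},X^k)$. The \emph{increments} of the array are $D_k=\sm{X^k}-\sm{X^{k-1}}$, with $\sm{X^0}=0$. Then
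\begin{equation}\label{eq:laplace}
\phi_\lambda(x)=\EE_x\,e^{\lambda_1D_1+\dots+\lambda_nD_n}.
\end{equation}
Thus $|\phi_\lambda|\le1$ for $\lambda\in i\R^n$, and the increments are exchangeable. Their joint law is log-concave, being an affine image of a log-concave law \cite{Borell}. For a probability measure $\mu$ on $\R^n$ we write $\PP_\mu=\int\PP_x\,\mu(dx)$ and
\[
\widehat\mu(\lambda)=\int\phi_\lambda\,d\mu\qquad(\lambda\in i\R^n).
\]
We call $\widehat\mu$ the \emph{transform} of $\mu$. It is the characteristic function of the increments under $\PP_\mu$.

We need four known identities. The first concerns the Baxter kernel
\[
B_\theta(z,y)=\exp\Bigl(\theta\bigl(\sm{z}-\sm{y}\bigr)-\sum_{i=1}^ne^{z_i-y_i}-\sum_{i=1}^{n-1}e^{y_{i+1}-z_i}\Bigr)\qquad(z,y\in\R^n).
\]
For $\theta>0$ let $K_\theta(z,y)=\Gamma(\theta)^{-n}B_\theta(z,y)\Psi_0(y)/\Psi_0(z)$. By \cite{GLO} (see also \cite{COSZ}),
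\begin{equation}\label{eq:baxter}
\int_{\R^n}K_\theta(z,y)\,\phi_\lambda(y)\,dy=\phi_\lambda(z)\prod_{j=1}^n\frac{\Gamma(\theta-\lambda_j)}{\Gamma(\theta)}\qquad(\lambda\in i\R^n).
\end{equation}
In particular $K_\theta(z,\cdot)$ is a probability density. Comparing the definitions, we see that
\begin{equation}\label{eq:QB}
Q_\theta(x,y)=e^{\theta x_1}\exp(-e^{y_1-x_1})\,B_\theta(z,y)\qquad\text{for }x=(x_1,z)\in\R\times\R^n.
\end{equation}
The second is the Bump--Stade identity \cite{Stade,OSZ}:
\begin{equation}\label{eq:stade}
\int_{\R^n}\exp(-e^{-x_n})\,\Psi_{-b}(x)\Psi_\lambda(x)\,dx=\prod_{l,j=1}^n\Gamma(b_l-\lambda_j)\qquad\bigl(b\in(0,\infty)^n,\ \lambda\in i\R^n\bigr).
\end{equation}
The third is the difference equation in the spectral parameter \cite{KL,Babelon}. If the $\lambda_j$ are distinct and $\mathbf e_j$ are the unit vectors, then
\begin{equation}\label{eq:dual}
e^{x_1}\phi_\lambda(x)=\sum_{j=1}^n\frac{\phi_{\lambda+\mathbf e_j}(x)}{\prod_{l\ne j}(\lambda_j-\lambda_l)}.
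\end{equation}
The fourth is the Plancherel theorem \cite{KL,Kozlowski}. The map $f\mapsto\tilde f(\tau)=\int f(x)\Psi_{-i\tau}(x)\,dx$ extends from $C_c^\infty(\R^n)$ to an isometry of $L^2(dx)$ into $L^2(s(\tau)\,d\tau)$, where
\begin{equation}\label{eq:sklyanin}
s(\tau)=\frac1{(2\pi)^nn!}\prod_{j<l}\frac{(\tau_j-\tau_l)\sinh\pi(\tau_j-\tau_l)}{\pi}\le C_n\exp\Bigl(4n\sum_j|\tau_j|\Bigr).
\end{equation}

Finally, for $b>0$ put
\[
g_b(\lambda)=\frac{\Gamma(b+\lambda)}{\Gamma(b)\,b^\lambda}.
\]
This is the Laplace transform of $\log(\xi/b)$, where $\xi$ is a gamma variable of shape $b$. The variance of $\log\xi$ is $\sum_{l\ge0}(b+l)^{-2}\ge1/b$. We have
\begin{gather}
\log g_b(\lambda)=\frac{\lambda(\lambda-1)}{2b}+O(b^{-2})\qquad(b\to\infty,\ \text{locally uniformly in }\lambda),\label{eq:stirling}\\
|g_b(i\tau)|\le\exp\bigl(-\tfrac14\min(\tau^2/b,|\tau|)\bigr)\qquad(\tau\in\R).\label{eq:decay}
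\end{gather}
The first is Stirling's formula. The second follows from
\[
-2\log|g_b(i\tau)|=\sum_{l\ge0}\log\Bigl(1+\frac{\tau^2}{(b+l)^2}\Bigr)\ge\int_{\max(b,|\tau|)}^\infty\frac{\tau^2}{2t^2}\,dt .
\]

\section{The positive product formulas for the Whittaker functions}\label{sec:main}

For $n=1$, formula \eqref{eq:product} says that $F(\lambda)=\int e^{\lambda t}\nu(dt)$ for a probability measure $\nu$ on $\R$. From now on $F$ always denotes a function of this form. It is defined on $i\R$, and also on $\R$ if the value $+\infty$ is allowed.

\begin{definition}
The function $F$ is \emph{Whittaker-positive} if, for every $n$, the product $\prod_{j=1}^nF(\lambda_j)$ is the transform of a probability measure $\mu_n$ on $\R^n$. It is \emph{weakly Whittaker-positive} if, for every $n$, this product is the pointwise limit on $i\R^n$ of a sequence of transforms.
\end{definition}

The first property means that $D_1,\dots,D_n$ are independent with law $\nu$ under $\PP_{\mu_n}$. By \eqref{eq:laplace}, formula \eqref{eq:product} then holds for real $\lambda$ as well.

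Let $\Omega$ be the set of all $\omega=(c,\gamma,\alpha,\beta)$, where $c\in\R$, $\gamma\ge0$, and $\alpha,\beta$ are nondecreasing sequences of positive numbers (empty, finite or infinite) with $\sum\alpha_i^{-1}+\sum\beta_j^{-1}<\infty$. Let $\Omega_0$ be the subset where $\gamma>0$ or at least one of the sequences is infinite. We denote the function \eqref{eq:Fomega} by
\[
F_\omega(\lambda)=e^{c\lambda+\gamma\lambda^2/2}\prod_ig_{\alpha_i}(\lambda)\prod_jg_{\beta_j}(-\lambda).
\]
By \eqref{eq:stirling} the product converges to a meromorphic function without zeros, and by L\'evy's continuity theorem it is the Laplace transform of a probability measure $\nu_\omega$. Its poles, counted with multiplicity, are the points $\beta_j+m$ and $-\alpha_i-m$ with $m=0,1,\dots$. They determine $\beta_1,\beta_2,\dots$ and $\alpha_1,\alpha_2,\dots$ in turn, so $F_\omega$ determines $\omega$.

\begin{theorem}\label{thm:main}
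\textbf{(a)} $F$ is Whittaker-positive if and only if $F=F_\omega$ for some $\omega\in\Omega_0$. The measures $\mu_n$ are then unique.

\textbf{(b)} $F$ is weakly Whittaker-positive if and only if $F=F_\omega$ for some $\omega\in\Omega$.
\end{theorem}

The proof is divided into seven lemmas. The first three are general properties of the transform, and the fourth constructs the measures $\mu_n$. The last three show that there are no other solutions.

\begin{lemma}\label{lem:unique}
Let $\mu$ be a probability measure on $\R^n$ and $f\in C_c^\infty(\R^n)$. Then
\begin{equation}\label{eq:inversion}
\int\frac{f}{\Psi_0}\,d\mu=\lim_{t\downarrow0}\int_{\R^n}e^{-t\|\tau\|^2}\tilde f(\tau)\,\widehat\mu(i\tau)\,s(\tau)\,d\tau .
\end{equation}
Hence $\widehat\mu$ determines $\mu$. If $\|\widehat\mu\|_1:=\int|\widehat\mu(i\tau)|s(\tau)\,d\tau$ is finite, then $\mu(dx)\le\|\widehat\mu\|_1\Psi_0(x)^2dx$.
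\end{lemma}

\begin{proof}
The potential in \eqref{eq:toda} is smooth and nonnegative, so $H$ is essentially self-adjoint on $C_c^\infty$. The Plancherel isometry therefore carries $e^{-tH}$ into multiplication by $e^{-t\|\tau\|^2}$, and
\[
(e^{-tH}f)(x)=\int e^{-t\|\tau\|^2}\tilde f(\tau)\Psi_{i\tau}(x)s(\tau)\,d\tau .
\]
Since $|\tilde f|\le\int|f|\Psi_0\,dx$ and $|\Psi_{i\tau}|\le\Psi_0$, Fubini's theorem and \eqref{eq:sklyanin} show that the integral on the right of \eqref{eq:inversion} equals $\int\Psi_0^{-1}e^{-tH}f\,d\mu$.

By the Feynman--Kac formula, $e^{-tH}$ has a nonnegative kernel and $e^{-tH}f\to f$ pointwise as $t\downarrow0$. Moreover $e^{-tH}\Psi_0\le\Psi_0$, because $H\Psi_0=0$ and a nonnegative local martingale is a supermartingale. Thus $\Psi_0^{-1}|e^{-tH}f|\le\sup|f/\Psi_0|$, and \eqref{eq:inversion} follows by dominated convergence. For the last assertion, apply \eqref{eq:inversion} to $f\Psi_0$ with $f\ge0$.
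\end{proof}

The next inequality compares a Whittaker function with the Gamma factors produced by the Baxter kernel.

\begin{lemma}\label{lem:monotone}
For $x\in\R^{n+1}$, $\theta>0$ and $t\ge0$,
\[
\phi_{\theta+t}(x)\ge e^{tx_1}\Bigl(\frac{\Gamma(\theta+t)}{\Gamma(\theta)}\Bigr)^n\phi_\theta(x).
\]
\end{lemma}

\begin{proof}
Write $x=(x_1,z)$. Placing $\theta$ in the last position of the spectral parameter and using \eqref{eq:QB}, we get
\[
\Psi_0(x)\,\phi_\theta(x)=e^{\theta x_1}\Gamma(\theta)^n\Psi_0(z)\,a(\theta),\qquad a(\theta)=\int\exp(-e^{y_1-x_1})K_\theta(z,y)\,dy .
\]
We must show that $a$ is nondecreasing. Expanding $\Psi_0(y)$, we regard $K_\theta(z,\cdot)$ as a marginal of a density on triangular arrays. The logarithm of this density is a sum of functions of one coordinate and of terms $-e^{u-v}$, so its mixed second derivatives are nonnegative. By the FKG inequality \cite{KR}, any two nonnegative decreasing functions of $y$ are positively correlated under $K_\theta(z,\cdot)$. Both $\exp(-e^{y_1-x_1})$ and $K_{\theta+t}(z,y)/K_\theta(z,y)=\mathrm{const}\cdot e^{-t\sm{y}}$ are decreasing. Hence $a(\theta+t)\ge a(\theta)$.
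\end{proof}

\begin{lemma}\label{lem:levy}
Let $\mu^{(k)}$ be probability measures on $\R^n$ with $\sup_k\|\widehat{\mu^{(k)}}\|_1<\infty$. If their transforms converge pointwise to a function continuous at $0$, then the limit is the transform of a probability measure.
\end{lemma}

\begin{proof}
The functions $\phi_{i\tau}$ are bounded and continuous, so it is enough to prove that $(\mu^{(k)})$ is tight. By L\'evy's theorem the laws of $D_1$ under $\PP_{\mu^{(k)}}$ are tight. This settles the case $n=1$, so let $n\ge2$.

Given $\varepsilon>0$, choose $R>0$ with $\PP_{\mu^{(k)}}(|D_1|>R)\le\varepsilon$ for all $k$. The set $E=\{x:\PP_x(|D_1|>R)\le\frac13\}$ then satisfies $\mu^{(k)}(E)\ge1-3\varepsilon$. For $x\in E$, Borell's lemma for log-concave laws \cite{Borell} gives $\PP_x(|D_1|>tR)\le2^{-t/2}$ for $t\ge1$. Taking $\theta=1/(8R)$, we find that $\phi_{2\theta}/\phi_\theta$ is bounded on $E$. By Lemma~\ref{lem:monotone}, $x_1$ is bounded above on $E$. By the reflection in \eqref{eq:symm}, $x_n$ is bounded below on $E$. So $E\subset E_M=\{x_1\le M,\ x_n\ge-M\}$ for some $M$.

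Identity \eqref{eq:stade} with $b=(1,\dots,1)$ and $\lambda=0$ reads $\int\exp(-e^{-x_n}-\sm{x})\Psi_0^2\,dx=1$. Hence $\Psi_0^2$ is integrable on $E_M\cap\{\sm{x}\le0\}$, and by reflection on all of $E_M$. By Lemma~\ref{lem:unique}, the restrictions of the $\mu^{(k)}$ to $E_M$ are dominated by a single finite measure. Tightness follows.
\end{proof}

\begin{lemma}\label{lem:exist}
\textbf{(a)} If $F$ is weakly Whittaker-positive and $\gamma>0$, then $F(\lambda)e^{\gamma\lambda^2/2}$ is Whittaker-positive.

\textbf{(b)} $F_\omega$ is weakly Whittaker-positive for $\omega\in\Omega$, and Whittaker-positive for $\omega\in\Omega_0$.
\end{lemma}

\begin{proof}
Fix $n$. By \eqref{eq:symm} and \eqref{eq:baxter}, the set of transforms is stable under $\lambda\mapsto-\lambda$ and under multiplication by $\prod_je^{c\lambda_j}$, by $\prod_jg_b(-\lambda_j)$, and therefore by $\prod_jg_b(\lambda_j)$.

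(a) Suppose that $\widehat{\mu^{(k)}}\to\prod_jF(\lambda_j)$. The functions
\[
\widehat{\mu^{(k)}}(\lambda)\prod_{j=1}^ne^{\gamma\lambda_j/2}g_{k/\gamma}(\lambda_j)^k
\]
are transforms, and by \eqref{eq:stirling} they converge to $\prod_jF(\lambda_j)e^{\gamma\lambda_j^2/2}$. By \eqref{eq:decay}, their modulus at $\lambda=i\tau$ is at most $\prod_j\exp(-\frac14\min(\gamma\tau_j^2,k|\tau_j|))$. In view of \eqref{eq:sklyanin}, Lemma~\ref{lem:levy} applies to the terms with $k>16n$.

(b) By \eqref{eq:stade} and \eqref{eq:symm}, $\prod_{l,j=1}^ng_{b_l}(\pm\lambda_j)$ is a transform for either choice of a common sign. Letting all $b_l\to\infty$, we see that the constant $1$ is a limit of transforms. Multiplying these by partial products of $F_\omega$ shows that $F_\omega$ is weakly Whittaker-positive when $\gamma=0$. Part (a) then covers the case $\gamma>0$.

It remains to treat $\gamma=0$ with infinitely many Gamma factors. Let $F_k$ be the partial products of $F_\omega$. For large $k$ they contain $n$ factors of the same sign, so $\prod_jF_k(\lambda_j)$ is a transform. Its modulus decreases with $k$, and it is integrable against $s$ as soon as $F_k$ has more than $16n$ factors. Lemma~\ref{lem:levy} applies again.
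\end{proof}

We turn to the converse. The case $n=2$ already gives exponential moments.

\begin{lemma}\label{lem:logconcave}
If $F$ is Whittaker-positive, then $\nu$ has a log-concave density. The set of real points where $F$ is finite is an open interval $(-\alpha(F),\beta(F))$, with $0<\alpha(F),\beta(F)\le\infty$.
\end{lemma}

\begin{proof}
For $x\in\R^2$, under $\PP_x$ we have $(D_1,D_2)=(u+v,u-v)$, where $u=\sm{x}/2$ and $v$ has density proportional to $\exp(-2e^{(x_2-x_1)/2}\cosh v)$. In particular $\nu$ is absolutely continuous.

Add independent centred Gaussians of variance $\varepsilon$ to $D_1$ and $D_2$. This adds independent Gaussians to $u$ and $v$, and the density of $v$ remains even and log-concave, hence maximal at $0$. Averaging over $\mu_2$, we find that the smoothed density $f_\varepsilon$ of $\nu$ satisfies $f_\varepsilon(u+v)f_\varepsilon(u-v)\le f_\varepsilon(u)^2$. So $f_\varepsilon$ is log-concave. Log-concavity passes to weak limits, so $\nu$ has a log-concave density $f$ \cite{Borell}.

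Let $\beta=-\lim_{t\to\infty}t^{-1}\log f(t)\in(0,\infty]$. Then $F$ is finite on $[0,\beta)$. If $\beta<\infty$, concavity shows that $e^{\beta t}f(t)$ is nondecreasing, so $F(\beta)=\infty$. The negative half-line is treated in the same way.
\end{proof}

The following cancellation lemma is the central step.

\begin{lemma}\label{lem:cancel}
Let $F$ be Whittaker-positive. If $\beta=\beta(F)$ is finite, then $F(\lambda)/g_\beta(-\lambda)$ is Whittaker-positive. If $\alpha=\alpha(F)$ is finite, then $F(\lambda)/g_\alpha(\lambda)$ is Whittaker-positive.
\end{lemma}

\begin{proof}
By reflection it suffices to prove the first statement. Fix $n\ge1$, let $\PP=\PP_{\mu_{n+2}}$, and denote the last three rows by $Y=X^n$, $X=X^{n+1}$ and $W=X^{n+2}$. For $0<\theta<\beta$ define the probability measures
\[
\PP^\theta=\frac{e^{\theta D_{n+1}}}{F(\theta)}\,\PP,\qquad \widetilde\PP^\theta=\frac{e^{\theta D_{n+2}}}{F(\theta)}\,\PP .
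\]
Under $\widetilde\PP^\theta$, the conditional law of the first $n+1$ rows given $X$ is still $\PP_X$, and $D_1,\dots,D_{n+1}$ are still independent with law $\nu$. By Lemma~\ref{lem:unique}, $X$ has law $\mu_{n+1}$. Hence
\begin{equation}\label{eq:indep}
\text{the law of $(Y,X)$ under $\widetilde\PP^\theta$ does not depend on $\theta$.}
\end{equation}
In the same way, $Y$ has law $\mu_n$ under $\PP^\theta$. Also, $F(\theta)\to\infty$ as $\theta\uparrow\beta$, by Lemma~\ref{lem:logconcave} and Fatou's lemma. Therefore $\PP^\theta(D_{n+1}\le R)\le e^{\theta R}/F(\theta)\to0$ for every $R$.

\emph{Step 1: the laws of $Z=(X_2,\dots,X_{n+1})$ under $\PP^\theta$, $0<\theta<\beta$, are tight.} We use the geometric Bender--Knuth involution \cite{Kirillov}. For $1\le i\le n+1$ put
\[
a_i=e^{Y_i}+e^{W_{i+1}},\qquad b_i=e^{-Y_{i-1}}+e^{-W_i},\qquad r_i=2\sqrt{a_ib_i},\qquad V_i=X_i-\tfrac12\log\frac{a_i}{b_i},
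\]
omitting the terms with $Y_0$ and $Y_{n+1}$. The coordinate $X_i$ enters the density of the array only through the factor
\[
\exp(-a_ie^{-X_i}-b_ie^{X_i})=\exp(-r_i\cosh V_i).
\]
Since $a_i/b_{i+1}=e^{Y_i+W_{i+1}}$ for $i\le n$, we have $\prod_ia_i/b_i=e^{\sm{Y}+\sm{W}}$. Consequently
\[
D_{n+1}=\tfrac12\bigl(\sm{W}-\sm{Y}\bigr)+\sm{V},\qquad D_{n+2}=\tfrac12\bigl(\sm{W}-\sm{Y}\bigr)-\sm{V}.
\]
The map $V\mapsto-V$ thus preserves the law of $(Y,X,W)$ under $\PP$ and exchanges $D_{n+1}$ with $D_{n+2}$. So the law of $X$ under $\PP^\theta$ is the law of $X-2V$ under $\widetilde\PP^\theta$. By \eqref{eq:indep}, it remains to show that $V_i$ is tight under $\widetilde\PP^\theta$ for each $i\ge2$.

Under $\widetilde\PP^\theta$, given $(Y,W)$, the variable $V_i$ has density proportional to $e^{-\theta v-r_i\cosh v}$. It is therefore nonpositive with conditional probability at least $\frac12$. When $V_i\le0$ and $i\ge2$,
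\[
e^{X_i-Y_{i-1}}\le b_ie^{X_i}=\tfrac12r_ie^{V_i}\le r_i .
\]
It follows that
\[
\widetilde\PP^\theta(r_i<\varepsilon)\le2\,\widetilde\PP^\theta\bigl(e^{X_i-Y_{i-1}}<\varepsilon\bigr).
\]
By \eqref{eq:indep} the right side is independent of $\theta$, and it tends to $0$ with $\varepsilon$. On the event $r_i\ge\varepsilon$, the conditional density of $|V_i|$ is proportional to $\cosh(\theta v)e^{-r_i\cosh v}$. Its ratio to $\cosh(\beta v)e^{-\varepsilon\cosh v}$ is nonincreasing on $[0,\infty)$, so $|V_i|$ is stochastically dominated by a fixed law. This completes Step 1.

\emph{Step 2: passage to the limit.} We have $X_1=D_{n+1}+\sm{Y}-\sm{Z}$, so $e^{-X_1}\to0$ in $\PP^\theta$-probability as $\theta\uparrow\beta$. Along some sequence $\theta\uparrow\beta$, the law of $Z$ converges to a probability measure $\mu_n'$ on $\R^n$.

By \eqref{eq:QB}, the conditional density of $Y$ given $X$ under $\PP^\theta$ is proportional to $\exp(-e^{y_1-X_1})K_\theta(Z,y)$. Hence, for $\lambda\in i\R^n$,
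\[
\prod_{j=1}^nF(\lambda_j)=\EE^\theta\phi_\lambda(Y)=\EE^\theta h(\theta,e^{-X_1},Z),\qquad
h(\theta,w,z)=\frac{\int\exp(-we^{y_1})K_\theta(z,y)\phi_\lambda(y)\,dy}{\int\exp(-we^{y_1})K_\theta(z,y)\,dy}.
\]
The function $h$ is bounded by $1$. It is continuous on $(0,\infty)\times[0,\infty)\times\R^n$, because $(\theta,z)\mapsto K_\theta(z,\cdot)$ is continuous in $L^1$ by Scheff\'e's lemma. Taking the limit and using \eqref{eq:baxter}, we obtain
\[
\prod_{j=1}^nF(\lambda_j)=\int h(\beta,0,z)\,\mu_n'(dz)=\widehat{\mu_n'}(\lambda)\prod_{j=1}^n\frac{\Gamma(\beta-\lambda_j)}{\Gamma(\beta)}.
\]
Divide by the Gamma factors, and translate $\mu_n'$ to account for the powers of $\beta$ in $g_\beta$. The case $n=1$ shows that $F(\lambda)/g_\beta(-\lambda)$ comes from a probability measure on $\R$, and the general case shows that it is Whittaker-positive.
\end{proof}

The last lemma treats the case in which nothing is left to cancel.

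\begin{lemma}\label{lem:entire}
If $F$ is Whittaker-positive and finite on $\R$, then $F(\lambda)=e^{c\lambda+\gamma\lambda^2/2}$ with $\gamma>0$.
\end{lemma}

\begin{proof}
Let $G(\lambda)=F(\lambda+1)/F(\lambda)$, a positive smooth function on $\R$. Integrating \eqref{eq:dual} against $\mu_n$ gives
\begin{equation}\label{eq:moment}
\int e^{x_1}\phi_\lambda(x)\,\mu_n(dx)=G[\lambda_1,\dots,\lambda_n]\prod_{j=1}^nF(\lambda_j),
\end{equation}
where $G[\,\cdot\,]$ is the divided difference. This holds at first for distinct real $\lambda_j$. Since $\phi_\lambda$ is convex in $\lambda$, it is locally dominated by the sum of its values at finitely many such points. So \eqref{eq:moment} extends to all $\lambda\in\R^n$.

Taking all $\lambda_j$ equal, we see that every derivative of $G$ is positive on $\R$. By Bernstein's theorem $G$ is a Laplace transform of a positive measure, so $\log G$ is convex. The same argument applied to $F(-\lambda)$ shows that $-\log G(-\lambda-1)$ is convex. Hence $G(\lambda)=G(0)e^{\gamma\lambda}$, and $\gamma>0$ because $G'>0$. Equivalently,
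\[
F(\lambda)=e^{c\lambda+\gamma\lambda^2/2}p(\lambda)\qquad(\lambda\in\R)
\]
for some $c\in\R$ and some positive function $p$ of period $1$.

We show that $p$ is constant by an argument of Bohr--Mollerup type. Let $\theta>0$ and $t\ge1$. Integrate Lemma~\ref{lem:monotone} against $\mu_{n+1}$, and apply Jensen's inequality for the probability measure $\phi_\theta\,\mu_{n+1}/F(\theta)$. Together with \eqref{eq:moment} this yields
\[
\frac{F(\theta+t)}{F(\theta)}\ge\Bigl(\frac{\Gamma(\theta+t)}{\Gamma(\theta)}\Bigr)^nG[0,\dots,0,\theta]^{\,t},
\]
where $0$ is repeated $n$ times. For our exponential $G$,
\[
G[0,\dots,0,\theta]=\theta^{-n}G(\theta)\,P_n(\gamma\theta),\qquad P_n(u)=e^{-u}\sum_{m\ge n}\frac{u^m}{m!}.
\]
After division by $G(\theta)^t$, the inequality becomes
\[
e^{\gamma t(t-1)/2}\,\frac{p(\theta+t)}{p(\theta)}\ge g_\theta(t)^n\,P_n(\gamma\theta)^t .
\]
Fix $\theta_0\in\R$ and $0<\kappa<\gamma$. Let $\theta\to\infty$ through $\theta_0+\mathbb{Z}$, with $n=\lfloor\kappa\theta\rfloor$. Then $P_n(\gamma\theta)\to1$ by the law of large numbers for the Poisson distribution, and $g_\theta(t)^n\to e^{\kappa t(t-1)/2}$ by \eqref{eq:stirling}. Letting $\kappa\uparrow\gamma$, we conclude that $p(\theta_0+t)\ge p(\theta_0)$ for all $\theta_0\in\R$ and $t\ge1$. A periodic function with this property is constant.
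\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Sufficiency in both parts is Lemma~\ref{lem:exist}(b), and the uniqueness of $\mu_n$ is Lemma~\ref{lem:unique}.

(a) Let $F_0=F$ be Whittaker-positive. Given $F_{k-1}$, put $b_k=\min(\alpha(F_{k-1}),\beta(F_{k-1}))$. If $b_k<\infty$, let $F_k$ be the Whittaker-positive function obtained by cancelling the corresponding factor in Lemma~\ref{lem:cancel}. Thus
\[
F(\lambda)=F_k(\lambda)\prod_{l\le k}g_{b_l}(\epsilon_l\lambda)\qquad(\lambda\in i\R),
\]
with signs $\epsilon_l=\pm1$. If the procedure stops, the last quotient is a Gaussian with $\gamma>0$ by Lemma~\ref{lem:entire}, and we are done.

Suppose that it never stops. Variances add under convolution, and $\nu$ has finite variance by Lemma~\ref{lem:logconcave}. Hence $\sum_l1/b_l<\infty$. The product over all $l$ therefore converges, and $F_k$ converges on $i\R$ to the Laplace transform $F_\infty$ of a probability measure. By construction $F_\infty$ is weakly Whittaker-positive. Its measure is a convolution factor of the measure of $F_k$, so $F_\infty$ is finite on $(-b_{k+1},b_{k+1})$ for every $k$, and hence on $\R$. By Lemmas~\ref{lem:exist}(a) and~\ref{lem:entire}, $F_\infty(\lambda)e^{\lambda^2/2}$ is a Gaussian. Thus $F_\infty(\lambda)=e^{c\lambda+\gamma\lambda^2/2}$, and $\gamma\ge0$ since $|F_\infty|\le1$ on $i\R$. So $F=F_\omega$ with $\omega\in\Omega_0$.

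(b) Let $F$ be weakly Whittaker-positive. By Lemma~\ref{lem:exist}(a) and part (a), $F(\lambda)e^{\varepsilon\lambda^2/2}=F_{\omega(\varepsilon)}(\lambda)$ for every $\varepsilon>0$. The parameters are unique, so the Gaussian parameters satisfy $\gamma(1)=\gamma(\varepsilon)+1-\varepsilon$ for $0<\varepsilon<1$. Hence $\gamma(1)\ge1$. Lowering this parameter by $1$ gives $\omega\in\Omega$ with $F=F_\omega$.
\end{proof}

\begin{remark}
\textbf{(a)} By Theorem~\ref{thm:main}, if $D$ has law $\nu$ and $F$ is Whittaker-positive, then $e^D$ is a product of independent lognormal, gamma and inverse gamma variables. In particular $\nu$ is infinitely divisible, and the product of two Whittaker-positive functions is Whittaker-positive.

\textbf{(b)} For $n=2$, formula \eqref{eq:product} says that the density $f$ of $\nu$ makes $f(u+v)f(u-v)$ a Laplace transform in the variable $\cosh v$. This is Bondesson's hyperbolic complete monotonicity \cite{Bondesson} for the law of $e^D$. That class is strictly larger. For example, it contains $f(t)=\mathrm{const}\cdot e^{-\cosh t}$, which Lemma~\ref{lem:entire} excludes.

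\textbf{(c)} We have $g_{\varepsilon b}(\varepsilon\lambda)\to(1+\lambda/b)^{-1}$ as $\varepsilon\to0$. The Gamma factors thus degenerate to the factors that appear in the theorems of Schoenberg, Pickrell and Olshanski--Vershik.
\end{remark}

\section{The Gibbs measures associated with the Whittaker functions}\label{sec:gibbs}

The laws $\PP_x$ are the local specifications of a random surface on an infinite triangular array.

\begin{definition}
A \emph{Whittaker Gibbs measure} is a probability law for an array $(X^1,X^2,\dots)\in\prod_{n\ge1}\R^n$ such that, for every $n$, the conditional law of $(X^1,\dots,X^n)$ given $(X^k)_{k\ge n}$ is $\PP_{X^n}$.
\end{definition}

Let $\omega\in\Omega_0$, and let $\mu_n$ be the measures given by Theorem~\ref{thm:main}. Under $\PP_{\mu_{n+1}}$ the law of $X^n$ has transform $\prod_{j\le n}F_\omega(\lambda_j)$, so it equals $\mu_n$ by Lemma~\ref{lem:unique}. The laws $\PP_{\mu_n}$ are therefore consistent and define a Whittaker Gibbs measure $\mathbf P_\omega$. It is the only one whose increments are independent with law $\nu_\omega$. For $F_\omega(\lambda)=e^{\gamma\lambda^2/2}$ it is the law at time $\gamma$ of O'Connell's array \cite{OConnell}.

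We make $\Omega_0$ a standard Borel space by means of the coordinates $c,\gamma,\alpha_i^{-1},\beta_j^{-1}$, setting missing reciprocals equal to zero. By \eqref{eq:inversion}, $\mathbf P_\omega$ depends measurably on $\omega$.

\begin{theorem}\label{thm:gibbs}
Every Whittaker Gibbs measure equals $\int_{\Omega_0}\mathbf P_\omega\,\varpi(d\omega)$ for a unique probability measure $\varpi$ on $\Omega_0$. In particular, the extreme Whittaker Gibbs measures are exactly the $\mathbf P_\omega$ with $\omega\in\Omega_0$.
\end{theorem}

\begin{proof}
As in the classical cases \cite{OV}, extremality reduces to multiplicativity. Under a Gibbs measure the infinite sequence $(D_k)$ is exchangeable. By de Finetti's theorem its empirical measures converge almost surely to a random probability measure $\nu$, and given $\nu$ the $D_k$ are independent with law $\nu$.

For every $n$, the measure $\nu$ is a function of $(D_k)_{k>n}$, and hence of $(X^k)_{k\ge n}$. Conditioning on $\nu$ therefore preserves the Gibbs property almost surely, since that property can be expressed by countably many identities between expectations. It follows that the Laplace transform of $\nu$ is almost surely Whittaker-positive. By Theorem~\ref{thm:main}, $\nu=\nu_\omega$ for some $\omega\in\Omega_0$, and the conditional law of the array is $\mathbf P_\omega$.

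The map $\omega\mapsto\nu_\omega$ is Borel and injective, so it has a Borel inverse on its image. We take for $\varpi$ the law of $\omega$. Conversely, in any such representation the law of $\nu$ is the image of $\varpi$ under this map, which proves uniqueness.
\end{proof}

\section{Application to Whittaker functions of large rank}\label{sec:limits}

We now describe the possible limits of $\phi_\lambda(x)$ when the number of nonzero spectral parameters is fixed and the rank tends to infinity. The first step is an approximate factorization. Let $\sigma(x)^2$ be the variance of $D_1$ under $\PP_x$.

\begin{lemma}\label{lem:factor}
There is an absolute constant $C$ such that, for $N\ge\max(n,2)$, $x\in\R^N$ and $\lambda\in i\R^n$,
\[
\Bigl|\phi_\lambda(x)-\prod_{j=1}^n\phi_{\lambda_j}(x)\Bigr|\le\frac{n^2}N+C\sigma(x)\sqrt{\frac{\log N}N}\,\sum_{j=1}^n|\lambda_j| .
\]
\end{lemma}

\begin{proof}
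We use Klartag's bound on the Poincar\'e constant \cite{Klartag}. It implies that, for a log-concave law in dimension $m$ with covariance $v\cdot\mathrm{Id}$, every $L$-Lipschitz function has variance at most $C_0vL^2\log(m+1)$, where $C_0$ is absolute.

Under $\PP_x$ the vector $(D_1,\dots,D_N)$ is log-concave and exchangeable, and its sum is constant. So its covariance on the supporting hyperplane is $\frac N{N-1}\sigma(x)^2\,\mathrm{Id}$. The function $M_j=N^{-1}\sum_ke^{\lambda_jD_k}$ has modulus at most $1$, mean $\phi_{\lambda_j}(x)$, and Lipschitz constant at most $|\lambda_j|/\sqrt N$. Therefore
\[
\Bigl|\EE_x\prod_jM_j-\prod_j\phi_{\lambda_j}(x)\Bigr|\le\sum_j\EE_x\bigl|M_j-\EE_xM_j\bigr|\le C\sigma(x)\sqrt{\frac{\log N}N}\,\sum_j|\lambda_j| .
\]
Now expand $\prod_jM_j$ as an average over $n$-tuples of indices. Each tuple of distinct indices contributes $\phi_\lambda(x)$ to the expectation. The remaining tuples form a proportion at most $n^2/(2N)$, which gives the first error term.
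\end{proof}

\begin{theorem}\label{thm:limits}
Let $x^N\in\R^N$, and suppose that $\phi_\lambda(x^N)$ converges, for every $\lambda\in i\R$, to a function continuous at $0$. Then there is $\omega\in\Omega$ such that
\[
\lim_{N\to\infty}\frac{\Psi_{(\lambda_1,\dots,\lambda_n,0,\dots,0)}(x^N)}{\Psi_0(x^N)}=\prod_{j=1}^nF_\omega(\lambda_j)\qquad(n\ge1,\ \lambda\in i\R^n).
\]
Every $\omega\in\Omega$ arises in this way.
\end{theorem}

\begin{proof}
By L\'evy's theorem, the laws of $D_1$ under $\PP_{x^N}$ converge weakly. Let $F$ be the Laplace transform of the limit. A tight family of log-concave laws has bounded variances, by Borell's lemma. Lemma~\ref{lem:factor} thus gives $\phi_\lambda(x^N)\to\prod_jF(\lambda_j)$ on $i\R^n$. The function $\lambda\mapsto\phi_\lambda(x^N)$ on $i\R^n$ is the transform of the law of $X^n$ under $\PP_{x^N}$. So $F$ is weakly Whittaker-positive, and $F=F_\omega$ by Theorem~\ref{thm:main}(b).

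Conversely, let $\omega\in\Omega_0$ and let the array have law $\mathbf P_\omega$. For bounded continuous $f$, the Gibbs property and exchangeability give
\[
\EE_{X^N}f(D_1)=\mathbf E_\omega\bigl[f(D_1)\mid(X^k)_{k\ge N}\bigr]=\mathbf E_\omega\Bigl[\frac1N\sum_{l\le N}f(D_l)\Bigm|(X^k)_{k\ge N}\Bigr].
\]
The middle expression is a reverse martingale, so it converges almost surely. The last expression converges in $L^2$ to $\int f\,d\nu_\omega$. Using a countable convergence-determining family of functions $f$, we see that almost every realization $x^N=X^N$ has the required limit. A general $\omega\in\Omega$ is reached by replacing $\gamma$ with $\gamma+1/k$ and applying a diagonal argument.
\end{proof}

Theorem~\ref{thm:limits} identifies the set of limits. It does not give a criterion for convergence in terms of the coordinates of $x^N$, such as is known in the classical cases \cite{OV,OO}.

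\end{document}
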